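\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Long time solutions of the water wave equations in finite depth with arbitrary surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two-dimensional water waves on the real line over a flat bottom, for an arbitrary Bond number $\beta\ge0$. We prove that for every $p<8$, data of size $\eps$ in a sufficiently high Sobolev norm give solutions which exist and remain of size $\mathcal O(\eps)$ up to time $\eps^{-p}$. No spatial localization and no non-resonance condition is assumed. In particular, the result covers the range $0<\beta<1/3$, in which there are three-wave resonances.\\
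The proof estimates the flux of energy through a large wave number by means of modified local conservation laws and interaction Morawetz estimates. All smaller wave numbers, including the resonant ones, enter only through the exact conservation of energy and momentum.
\end{abstract}

\section{Introduction}
\label{sec1}

This paper concerns the two-dimensional water wave problem in a canal of finite depth. With gravity and depth normalized to one, and with the Bond number $\beta\ge0$ measuring surface tension, it reads \cite{Za,CS}
\begin{equation}\label{WW}
\partial_t\eta=G(\eta)\psi,\qquad
\partial_t\psi=-\eta-\frac{\psi_x^2}{2}+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}+\beta\,\partial_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}\,,
\end{equation}
where $x\in\R$. Here $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$, and $\phi$ is the harmonic function in $\{-1<y<\eta\}$ with $\phi=\psi$ on the surface and $\phi_y=0$ on the bottom. The velocity $(V,B)=\nabla\phi|_{y=\eta}$ at the surface satisfies
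\begin{equation}\label{VB}
\psi_x=V+B\eta_x,\qquad G(\eta)\psi=B-V\eta_x .
\end{equation}
With $D=-i\partial_x$ and $\ell(k)=(1+\beta k^2)^{1/2}$, we measure solutions by
\[
\cN(t)=\|\ell(D)\eta(t)\|_{H^s}+\|V(t)\|_{H^{s-1/2}}+\|B(t)\|_{H^{s-1/2}} .
\]
Our result is

\begin{theorem}\label{main}
Let $\beta\ge0$ and $p<8$. There is $s_0$ such that for every $s\ge s_0$ there are $\eps_0,C_1>0$ with the following property. If $\psi(0)\in L^2(\R)$ and $\cN(0)\le\eps\le\eps_0$, then the solution of \eqref{WW} exists for $|t|\le\eps^{-p}$ and satisfies
\[
\sup_{|t|\le\eps^{-p}}\cN(t)\le C_1\eps .
\]
\end{theorem}

No bound on $\|\psi(0)\|_{L^2}$ is required. As an example, a modulated wave packet of amplitude $\mu$ and length $1/\mu$ has $\cN=\mathcal O(\mu^{1/2})$. It therefore stays smooth almost up to time $\mu^{-4}$, whereas the time scale of the Nonlinear Schr\"odinger (NLS) approximation is $\mu^{-2}$. This holds for all carrier wave numbers and all Bond numbers, although for small $\beta>0$ resonances can invalidate that approximation, as shown in the periodic setting in \cite{SSZ}. For its validity we refer to \cite{Du}.

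D\"ull and He{\ss} \cite{DH} proved a life span of order $\eps^{-2}$ for the model $\partial_tu=-i\tanh(D)u-u\partial_xu$. They proposed extended life spans for \eqref{WW}, with and without surface tension, as a step toward global existence for small localized data. Theorem \ref{main} provides such life spans, far beyond $\eps^{-2}$. It does not settle the global problem. We also do not reach the endpoint $p=8$, and our $s_0$ tends to infinity as $p\to8$.
\medskip

We now describe the proof. A normal-form analysis of \eqref{WW} meets several obstacles at moderate wave numbers. There is a resonance at $k=0$, and there are arbitrarily small solitary waves. For $0<\beta<1/3$ there are also non-trivial three-wave resonances and an inflection point of the dispersion relation. We do not analyze any of these. Regularity can only be lost if energy travels to large wave numbers, so we estimate only the energy above a large wave number $b$.

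Interactions which involve a wave number above $b$ have no non-trivial three-wave resonances, whatever the value of $\beta$. Moreover, the group velocity of such a wave is separated from that of all much longer waves. It is therefore enough to know one exact conservation law for the whole part of the solution below $b$. We use the momentum if $\beta=0$ and the energy if $\beta>0$. Interaction Morawetz estimates then give an inequality of the form
\begin{equation}\label{ladder0}
Y(b)\lesssim\text{initial data}+\eps^{c}\,Y(b/L),\qquad c>0,
\end{equation}
where $Y(b)$ consists of the $L^2$-mass above $b$ and of bilinear space-time norms, and $L$ is a constant. A fixed number of iterations removes the last term, and the iteration never reaches small wave numbers. The exponent $8$ comes from interactions of waves with nearly equal group velocities. If their mass is $M\lesssim\eps^2$, they are harmless up to time $T$ as long as $M^4T\ll1$.

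This argument loses powers of the wave number, so we use it only up to a small negative power of $\eps$. Beyond that point the waves solve, up to negligible errors, a linear system with smooth coefficients. For this system we construct a modified energy with a spatial weight. The weight is the primitive of a conserved density. It expresses the fact that a very short wave crosses the rest of the solution only once.
\medskip

For $\beta=0$, Harrop-Griffiths, Ifrim and Tataru \cite{HIT} proved the life span $\eps^{-2}$ for \eqref{WW}. A recent preprint on large-time existence for gravity waves is \cite{FM}. With surface tension, the life span $\eps^{-2}$ was proved for capillary waves in deep water \cite{IT17} and, for all values of the parameters, for periodic waves \cite{BFF}. The latter paper already exploits that three-wave resonances involve only bounded wave numbers. Almost global existence for periodic waves is known outside an exceptional set of values of the surface tension \cite{BMM}. We know of no earlier bound beyond $\eps^{-2}$ for general small data on the line with $\beta>0$.

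For gravity waves in deep water, the bound $\eps^{-2}$ of \cite{HuIT} was improved in \cite{Wu,DIP} and brought to $\eps^{-4}$ by Zheng \cite{Zh}, and small localized solutions are global \cite{IP,AD}. The time scale $\eps^{-8}$ was conjectured by Ifrim and Tataru for one-dimensional cubic conservative flows, and they proved it for Schr\"odinger-type equations \cite{IT2,IT3}. Non-localized data for three-dimensional gravity waves in deep water are treated in \cite{IPT}, where work on the two-dimensional deep water case is announced.

We use several ideas of other authors. The modified density-flux identities, their use in translation-invariant interaction Morawetz estimates, and the interpolation leading to the exponent $8$ are due to Ifrim and Tataru \cite{IT1,IT2}, who build on \cite{CKSTT,PV}. Corrections of the energy in place of normal-form transforms are used in \cite{HITW,DH}. The positivity of the momentum flux underlies the Morawetz inequality of \cite{AIT}. Weights of the kind used for $\beta>0$ go back to Doi \cite{Doi}, and the paralinearization follows Alazard and M\'etivier \cite{AM}. What we add is the reduction to \eqref{ladder0}, which makes these methods insensitive to the resonances.
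\medskip

Section \ref{sec2} reduces the problem to a truncated Hamiltonian system. Section \ref{sec3} constructs the local conservation laws, and Section \ref{sec4} proves \eqref{ladder0}. Section \ref{sec5} treats the large wave numbers and completes the proof.
\medskip

{\bf Notation}. We write $u=\int\widehat u(k)e^{ikx}dk$ and $u^h=u(\cdot+h)$. We fix an even $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Implicit constants may depend on $\beta$, $p$ and $s$, but not on $\eps$. The letter $C$, when it occurs in an exponent, denotes a constant independent of $s$ and $\eps$. It is enlarged only finitely often, and so are the large constants $b_0$ and $L$, which may depend on $\beta$ and $s$. Space-time norms are taken over $[0,T]\times\R$.

\section{The truncated Hamiltonian system}
\label{sec2}

Put $v=\psi_x$. The Hamiltonian of \eqref{WW} is
\[
H=\frac12\int\big(\eta^2+\psi G(\eta)\psi\big)\,dx+\beta\int\big(\sqrt{1+\eta_x^2}-1\big)\,dx ,
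\]
and \eqref{WW} takes the form $\eta_t=-\partial_x\,\delta H/\delta v$, $v_t=-\partial_x\,\delta H/\delta\eta$. We use the following known facts, for large $s$.

\begin{itemize}
\item[(W)] (\cite{ABZ11} for $\beta>0$, \cite{ABZ14} for $\beta=0$.) If $\psi(0)\in L^2$ and $\cN(0)$ is small, there is a unique local solution such that $\psi$, $\ell(D)\eta$ and $(V,B)$ are continuous in time with values in $L^2$, $H^s$ and $H^{s-1/2}$. It conserves $H$, and it can be continued as long as $\cN$ stays small and $\|\psi\|_{L^2}$ stays bounded.
\item[(G)] (\cite[Chapters 2, 3 and Appendix A]{La}.) For $r\ge2$, the map $(\eta,v)\mapsto G(\eta)\psi$ is analytic from a neighborhood of $0$ in $H^{r+1}\times H^{r+1}$ to $H^r$. For $\eta$ small in $H^s$, the integral $\int\psi G(\eta)\psi\,dx$ is comparable to $\|v\|_{H^{-1/2}}^2$, and the $H^{s-2}$-norm of $\nabla\phi$ in the fluid domain is $\lesssim\|v\|_{H^{s-1}}$.
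\end{itemize}

The equations are reversible, and $\|\psi_t\|_{L^2}\lesssim1$ while $\cN$ is small. By (W) and continuity, Theorem \ref{main} therefore follows from the next statement.

\begin{proposition}\label{apriori}
Let $0<\delta<1$, let $s$ be large depending on $\delta$, and let $\eps_1$ be small depending on $s$ and $\beta$. If $\eps$ is small enough and a solution on $[0,T]$, $T\le\eps^{-8+\delta}$, satisfies $\cN(0)\le\eps$ and $\cN(t)\le\eps_1$, then $\cN(t)\lesssim\eps$ on $[0,T]$.
\end{proposition}

From now on we consider such a solution. Define
\[
c(k)=\ell(k)\Big(\frac{\tanh k}{k}\Big)^{1/2},\qquad \omega(k)=kc(k),\qquad d(k)=\frac{\ell(k)}{c(k)^{1/2}},
\]
and, for $\sigma=\pm1$,
\[
u^\sigma=\tfrac1{\sqrt2}\big(d(D)\eta+\sigma\,d(D)^{-1}v\big).
\]
The quadratic part of $H$ becomes $H_2=\frac12\sum_\sigma\int u^\sigma c(D)u^\sigma dx$, and $\partial_tu^\sigma=-\sigma\partial_x\,\delta H/\delta u^\sigma$.

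The function $\omega$ is smooth and odd, and $\omega'>0$. As $k\to\infty$ we have $\omega(k)=\mathrm{const}\cdot k^\varrho(1+\mathcal O(k^{-2}))$, where $\varrho=1/2$ if $\beta=0$ and $\varrho=3/2$ if $\beta>0$. This expansion may be differentiated. Hence, for $k\ge b_0$ and $|k'|\le k$,
\begin{equation}\label{disp}
|\omega''(k)|\gtrsim k^{-3/2},\qquad \pm\big(\omega'(k')-\omega'(k)\big)\ge0,\qquad \pm\big(c(k')-\omega'(k)\big)\gtrsim k^{-1/2},
\end{equation}
with the upper sign if $\beta=0$ and the lower sign if $\beta>0$.

Let $\Lambda=\eps^{-\theta}$. Everything in this section and the next holds for each sufficiently small $\theta>0$, provided $s$ is large depending on $\theta$. We will use two different values of $\theta$. Conservation of $H$ gives $\|u\|_{H^{-1/4}}\lesssim\eps$, and $\cN\le\eps_1$ gives $\|u\|_{H^{s-1}}\lesssim\eps_1$. Splitting at the wave number $\Lambda$, we get
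\begin{equation}\label{size}
\|u\|_{H^r}\lesssim\Lambda^{r+1}\eps\qquad(0\le r\le s-1).
\end{equation}

We write $\bk=(\sigma,k)$. A symbol $A(\bk_1,\dots,\bk_n)$ belongs to $\cS_n$ if it is smooth in $(k_1,\dots,k_n)$ and its derivatives of each order $i$ are $\lesssim(\Lambda+\max|k_j|)^{C(n+i)}$. We set
\[
\Op(A)[u]=\sum_{\sigma_1,\dots,\sigma_n}\int A(\bk_1,\dots,\bk_n)\prod_{j=1}^n\widehat u^{\sigma_j}(k_j)e^{ik_jx}\,dk_j .
\]
The integral of $\Op(A)[u]$ over $\R$ depends only on the symmetrization of $A$ on the hyperplane $\Pi_n=\{\sum k_j=0\}$. We call $A$ even or odd according to its behavior when all $k_j$ change sign.

\begin{lemma}\label{symbols}
The Taylor terms of $G(\eta)\psi$, as functions of $u$, have symbols in $\cS_n$. The Taylor terms of $H$ are $H_n=\int\Op(h_n)[u]\,dx$ with real, even, symmetric $h_n\in\cS_n$.
\end{lemma}

\textbf{Proof.} Green's formula with the harmonic function $e^{-ikx}\cosh(k(1+y))$ gives, as in \cite{AFM},
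\[
\int e^{-ikx}\Big(\cosh(k(1+\eta))\,G(\eta)\psi+i\sinh(k(1+\eta))\,v\Big)dx=0 .
\]
Divide by $\cosh k$ and expand in $\eta$. With $\tau_n=1$ for even $n$ and $\tau_n=\tanh D$ for odd $n$, this yields
\[
G(\eta)\psi=-\sum_{n\ge1}\frac{D^n\tau_n}{n!}\big(\eta^nG(\eta)\psi\big)-i\sum_{n\ge0}\frac{D^n\tau_{n+1}}{n!}\big(\eta^nv\big).
\]
By induction, the term of degree $n$ in $G(\eta)\psi$ is the derivative of a multilinear expression in $(\eta,v)$ with a symbol in $\cS_n$. One integration by parts gives $h_n\in\cS_n$. The symbols $h_n$ are real and even because $H$ is real and invariant under $(\eta,v)(x)\mapsto(\eta,v)(-x)$. \qed
\medskip

Let $N=\lceil s\rceil$ and
\[
H^\Lambda(u)=H_2(u)+\sum_{n=3}^NH_n\big(\chi(D/\Lambda)u\big),\qquad z=\chi(D/2\Lambda)u .
\]
From now on $h_n$ denotes the symbols of $H^\Lambda$, and $\Op(A)$ means $\Op(A)[z]$. The spectrum of $z$ lies in $[-4\Lambda,4\Lambda]$. The flow of $H^\Lambda$ conserves $H^\Lambda$ and the momentum $\frac12\sum_\sigma\sigma\int(z^\sigma)^2dx$.

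\begin{lemma}\label{trunc}
We have $\partial_tz^\sigma=-\sigma\partial_x\frac{\delta H^\Lambda}{\delta u^\sigma}(z)+e^\sigma$ with $\|e\|_{L^2}\lesssim\Lambda^{C-s}$.
\end{lemma}

\textbf{Proof.} By (G), the vector field for $u$ is analytic from a ball in some fixed space $H^{r}$ to $L^2$. By \eqref{size}, its terms of degree at least $N$ contribute $\lesssim(\Lambda^C\eps)^N\le\Lambda^{-s}$. The remaining terms are not affected by the cut-offs if the spectrum of $u$ lies in $|k|\le\Lambda/N$. So the cut-offs change them by $\lesssim\|\one_{|D|\ge\Lambda/N}u\|_{H^r}\lesssim\Lambda^{C-s}$. \qed
\medskip

We will localize in frequency at the scale $\lambda=\Lambda^{-C_0}$, where $C_0$ is a large constant independent of $s$. Put $\Gamma(x)=\lambda(1+\lambda^2x^2)^{-1}$. Then
\begin{equation}\label{Gamma}
|\Gamma'|\le\lambda\Gamma,\qquad\Gamma(x+h)\le2(1+h^2)\,\Gamma(x).
\end{equation}
Inserting cut-offs $\chi(k_j/4\Lambda)$ in a symbol $A\in\cS_n$ does not change $\Op(A)$. Hence $\Op(A)$ is an integral of products of translates of $z$ against a kernel which is $\lesssim\Lambda^{Cn}\prod_j(1+|h_j|)^{-4}$. By \eqref{size} and \eqref{Gamma}, for $n\ge2$,
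\begin{equation}\label{pointwise}
\Gamma*|\Op(A)|+\lambda\,|\Op(A)|\lesssim\Lambda^{Cn}\eps^{n-2}\,\Gamma*|z|^2 .
\end{equation}
The exponent $C$ here depends only on the symbol bounds of $A$.

We will also divide by the total wave number. If $A\in\cS_n$ vanishes on $\Pi_n$, then Taylor's formula gives
\begin{equation}\label{divide}
\Op(A)=\partial_x\Op(A'),\qquad A'\in\cS_n,\quad\supp A'\subset\supp A .
\end{equation}

\begin{lemma}\label{positive}
Let $\tilde z^\sigma=\phi_\sigma(D)z^\sigma$ with real even $\phi_\sigma$. Let $A_\sigma\in\cS_2$ be real and even, with bounds independent of $C_0$. Suppose that $A_\sigma(k,-k)\gtrsim\Lambda^{-3}$ within distance $1/8$ of $\supp\phi_\sigma\cap[-4\Lambda,4\Lambda]$. If $C_0$ is large enough, then
\[
\Gamma*\sum_\sigma\Op(A_\sigma)[\tilde z^\sigma]\gtrsim\Lambda^{-C}\,\Gamma*|\tilde z|^2 ,
\]
with $C$ independent of $C_0$.
\end{lemma}

\textbf{Proof.} Fix $\sigma$. Let $\tilde\phi$ be an even cut-off which is supported in this neighborhood and equals $1$ on the spectrum of $\tilde z^\sigma$. Put $q=A_\sigma(k,-k)^{1/2}\tilde\phi$. The symbol $\tilde\phi(k_1)\tilde\phi(k_2)A_\sigma-q(k_1)q(k_2)$ vanishes on $\Pi_2$. By \eqref{divide},
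\[
\Op(A_\sigma)[\tilde z^\sigma]=(q(D)\tilde z^\sigma)^2+\partial_x\Op(A')[\tilde z^\sigma].
\]
By \eqref{Gamma} and the kernel bound, the convolution of the last term with $\Gamma$ is $\lesssim\lambda\Lambda^C\,\Gamma*|\tilde z^\sigma|^2$. We recover $\tilde z^\sigma$ from $q(D)\tilde z^\sigma$ by the multiplier $A_\sigma(k,-k)^{-1/2}\tilde\phi$, and so $\Gamma*|\tilde z^\sigma|^2\lesssim\Lambda^C\,\Gamma*|q(D)\tilde z^\sigma|^2$. The assertion follows for large $C_0$. \qed

\section{Modified local conservation laws}
\label{sec3}

We call $\bk$ and $\bk'$ \emph{$r$-parallel} if $\sigma=\sigma'$ and $\big||k|-|k'|\big|\le r$. We set
\[
\omega^{[1]}(k_1,k_2)=\frac{\omega(k_1)+\omega(k_2)}{k_1+k_2}=\int_0^1\omega'\big(k_1-t(k_1+k_2)\big)\,dt .
\]
The following result extends a quadratic density to a local conservation law. For small wave numbers the density may agree with zero, with the momentum, or with the energy.

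\begin{proposition}\label{law}
Let $b\ge b_0$ and $\rho_2=\sum_\sigma\Op(A_\sigma)[z^\sigma]$ with real, even, symmetric $A_\sigma\in\cS_2$. Put $m_\sigma(k)=A_\sigma(k,-k)$. Assume that for $|k|\le b$ the weight $m_\sigma(k)$ agrees with one of the weights
\[
m^0_\sigma(k)=0,\qquad m^0_\sigma(k)=\sigma,\qquad m_\sigma^0(k)=c(k),\qquad m_\sigma^0(k)=-c(k).
\]
Then there is an identity
\begin{equation}\label{cons}
\partial_t\rho+\partial_xj=R+R_e,\qquad\|R_e\|_{L^1_x}\lesssim\Lambda^{C-s},
\end{equation}
where $\rho$, $j$ and $R$ are finite sums of terms $\Op(A)$ with $A\in\cS_n$ and $2\le n\le2N$. The quadratic parts of $\rho$ and $j$ are $\rho_2$ and $j_2=\sum_\sigma\Op(\sigma\omega^{[1]}A_\sigma)[z^\sigma]$. Moreover:\\[1mm]
{\bf a)} $R$ contains only terms of degree $n\ge4$. Their symbols are supported where $|\sum k_j|\le2\lambda$ and $\max|k_j|\ge b/L$. The quartic symbol vanishes wherever three of its arguments are pairwise $2$-parallel. If $m=m^0$ for all $k$, then $R=0$.\\[1mm]
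{\bf b)} If $A_\sigma$ vanishes unless $|k_1|,|k_2|\ge b$, then all symbols in $\rho$ and $j$ are supported where $\max|k_j|\ge b/L$, and
\begin{equation}\label{corr}
\|\rho-\rho_2\|_{L^1_x}\lesssim\Lambda^C\eps\,\|\one_{|D|\ge b/L}z\|_{L^2}^2 .
\end{equation}
\end{proposition}

\textbf{Proof.} We first correct the integral of $\rho_2$ along the flow of $H^\Lambda$, and then localize. The weight $m^0$ is the quadratic part of an exactly conserved functional $\mathcal I^0$, a multiple of the momentum or of $H^\Lambda$. It therefore suffices to correct the quadratic form with the weight $m^1=m-m^0$, which vanishes for $|k|\le b$.

Let $g_\sigma(k)=\sigma km^1_\sigma(k)$, which is odd in $k$, and put
\[
g_n=\sum_{j=1}^ng_{\sigma_j}(k_j),\qquad\Omega_n=\sum_{j=1}^n\sigma_j\omega(k_j).
\]
Inserting the equations and symmetrizing, we find
\begin{equation}\label{derivative}
\frac d{dt}\sum_\sigma\int z^\sigma m^1_\sigma(D)z^\sigma dx=\sum_{n=3}^N\int\Op(2ih_ng_n)\,dx .
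\end{equation}
The linear part of the flow multiplies a symbol of degree $n$ by $-i\Omega_n$.

\emph{The cubic correction.} We claim that $A_3=2h_3g_3/\Omega_3$ is smooth on $\Pi_3$ and satisfies the bounds of $\cS_3$. It is zero where $\max|k_j|\le b$. Elsewhere we order the variables so that $|k_3|\le|k_1|,|k_2|$. Then $k_1$ and $k_2$ have opposite signs, and $k:=\min\{|k_1|,|k_2|\}\ge b/2$.

If $\sigma_1\ne\sigma_2$, then $|\Omega_3|\ge\omega(|k_1|)+\omega(|k_2|)-\omega(|k_3|)\gtrsim1$. If $\sigma_1=\sigma_2$, then
\begin{align*}
\Omega_3&=k_3\Big(\sigma_3c(k_3)-\sigma_1\int_0^1\omega'(k_1+tk_3)\,dt\Big),\\
g_3&=k_3\Big(\sigma_3m^1_{\sigma_3}(k_3)-\int_0^1g_{\sigma_1}'(k_1+tk_3)\,dt\Big).
\end{align*}
Here $|k_1+tk_3|\ge k\ge|k_3|$. By \eqref{disp}, the first bracket has modulus $\gtrsim k^{-1/2}$. The factors $k_3$ cancel, and the claim follows. The symbol $A_3$ is real, even and symmetric.

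\emph{The quartic correction.} Adding $\int\Op(A_3)\,dx$ removes the cubic term in \eqref{derivative}. The quartic term then has the symbol $ir$, where $r$ is the symmetrization of
\[
2h_4g_4-9\sum_{\tau=\pm1}\tau(k_3+k_4)\,A_3\big(\bk_1,\bk_2,(\tau,k_3+k_4)\big)\,h_3\big((\tau,-k_3-k_4),\bk_3,\bk_4\big).
\]
It is real and odd, and it vanishes where $\max|k_j|\le b/2$. Define
\[
\Xi=1-\prod_{\text{triples }J\subset\{1,2,3,4\}}\Big(1-\prod_{i<j\text{ in }J}\one_{\sigma_i=\sigma_j}\,\chi\big(\tfrac13(|k_i|-|k_j|)\big)\Big).
\]
This function equals $1$ if three arguments are pairwise $3$-parallel, and it vanishes unless three arguments are pairwise $6$-parallel.

We claim that $A_4=\Xi r/\Omega_4$ is smooth on $\Pi_4$ and satisfies the bounds of $\cS_4$. On the support of $\Xi r$, three arguments have the same $\sigma$ and moduli $k+\mathcal O(1)$ with $k\gtrsim b$. In particular, $\Xi$ is smooth there. There are three cases.

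If these three wave numbers have the same sign, the fourth has modulus $3k+\mathcal O(1)$. Then $|\Omega_4|\gtrsim1$, because $3^\varrho\ne3$.

If their signs differ, the fourth has modulus $k+\mathcal O(1)$. If it belongs to $-\sigma$, then $|\Omega_4|\ge\omega(k)$.

In the remaining case all $\sigma_j$ equal $\sigma$, and we may assume $k_1,k_3>0>k_2,k_4$. In the coordinates $k_1$, $\mu_1=k_1+k_2$, $\mu_2=k_1+k_4$ on $\Pi_4$,
\[
\Omega_4=\sigma\mu_1\mu_2\int_0^1\!\!\int_0^1\omega''(k_1-t\mu_1-t'\mu_2)\,dt\,dt' ,
\]
and the integral has modulus $\gtrsim k^{-3/2}$. If $\mu_1=0$ or $\mu_2=0$, changing all signs only permutes the arguments. Since $r$ is odd and symmetric, it vanishes there. By Taylor's formula $r$ is divisible by $\mu_1\mu_2$, which proves the claim.

Adding $\int\Op(A_4)\,dx$ as well, we obtain a functional whose derivative is $\sum_{n\ge4}\int\Op(r_n)\,dx$, with $r_4=i(1-\Xi)r$. For $n\ge5$, $r_n$ consists of $2ih_ng_n$ and of compositions of $A_3$ and $A_4$ with the nonlinear terms. All $r_n$ vanish where $\max|k_j|\le b/L$.

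\emph{Localization.} Extend a symbol $A$ from $\Pi_n$ by $\tilde A=(A\circ\pi)\,\chi(\sum k_j/\lambda)$, where $\pi$ is the orthogonal projection onto $\Pi_n$. Let $\rho$ be the sum of $\rho_2$, of $\Op(\tilde A_3)+\Op(\tilde A_4)$, and of the densities of the terms of degree at least three in $\mathcal I^0$. Let $R=\sum\Op(\tilde r_n)$.

By Lemma \ref{trunc}, $\partial_t\rho=\sum_n\Op(d_n)+R_e$ with symmetric $d_n\in\cS_n$. The term $R_e$ collects the contributions of $e$ and satisfies the stated bound. By construction $d_n=r_n$ on $\Pi_n$, where $r_2=r_3=0$. Applying \eqref{divide} to $d_n-\tilde r_n$ gives \eqref{cons} and a).

In case b) we have $\mathcal I^0=0$, and the supports are as stated. On the supports of $\tilde A_3$ and $\tilde A_4$ the total wave number is small, so at least two arguments are $\ge b/L$ in modulus. We estimate two such factors in $L^2$ and the others in $L^\infty$, and obtain \eqref{corr}. \qed

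\section{The estimates for bounded wave numbers}
\label{sec4}

For $\bk=(\sigma,\kappa)$ define the narrow wave packet $w_\bk=\chi((D-\kappa)/\lambda)z^\sigma$. It vanishes for $|\kappa|>5\Lambda$, and changing the sign of $\kappa$ conjugates it. For $b\ge b_0$ let
\begin{align*}
M(b)&=\sup_{0\le t\le T}\|\one_{|D|\ge b}z\|_{L^2}^2,\\
Q(b)&=\sup\Big(\|w_\bk\,w_{\bk'}^h\|_{L^2_{t,x}}^2+\|\partial_x(w_\bk\,\overline{w_\bk^h})\|_{L^2_{t,x}}^2\Big),\\
Y(b)&=M(b)+\eps^{-\delta/2}Q(b).
\end{align*}
The supremum in $Q$ is taken over all $h\in\R$, all $\bk$ with $|\kappa|\ge b$, and all $\bk'$ which are not $1$-parallel to $\bk$. There is no lower bound on the wave number of $\bk'$. These functions are non-increasing in $b$, and \eqref{size} gives
\begin{equation}\label{trivial}
M(b)\lesssim\Lambda^C\eps^2,\qquad Y(b)\le\eps^{-9}.
\end{equation}

\begin{lemma}\label{L6}
If $|\kappa|\ge2b$, then $\|w_\bk\|_{L^6_{t,x}}^6\lesssim\Lambda^C\eps^{2\delta/3}Y(b)$.
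\end{lemma}

\textbf{Proof.} For $f=|w_\bk|^2$ we have $\|f\|_{L^\infty}^{3/2}\lesssim\|f\|_{L^1}^{1/2}\|f_x\|_{L^2}$. Hence $\int f^3dx\lesssim\|f\|_{L^1}^{5/3}\|f_x\|_{L^2}^{4/3}$, and H\"older's inequality in time gives
\[
\|w_\bk\|_{L^6_{t,x}}^6\lesssim\big(M(b)^4T\big)^{1/3}M(b)^{1/3}Q(b)^{2/3}.
\]
Now use $M^4T\lesssim\Lambda^C\eps^\delta$, $M\le Y$ and $Q\le\eps^{\delta/2}Y$. \qed

\begin{lemma}\label{multi}
Let $b\ge b_0L$ and $4\le n\le4N$. Let $A\in\cS_n$ be supported where $|\sum k_j|\le2\lambda$ and $\max|k_j|\ge b$. If $n=4$, assume that $A$ vanishes wherever three arguments are pairwise $2$-parallel. Then
\[
\|\Op(A)\|_{L^1_{t,x}}\lesssim\Lambda^C\,Y(b/L)\cdot\begin{cases}\eps^{\delta/2}&\text{if }n=4,\\ \eps^{7\delta/12}&\text{if }n\ge5.\end{cases}
\]
The bound is unchanged if each factor is translated by an arbitrary amount.
\end{lemma}

\textbf{Proof.} Use a partition of unity at scale $\lambda$ in each variable. It writes $\Op(A)$ as a superposition, of total mass $\lesssim\Lambda^{Cn}$, of products $\prod_jw_{\bk_j}^{h_j}$. In each product $|\sum\kappa_j|\lesssim\lambda$, and at least two of the $|\kappa_j|$ exceed $b/(2n)$.

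Choose $b_*\in[b/(4n),b/(2n)]$ such that no $|\kappa_j|$ lies in $[b_*-2,b_*)$. Call an index high if $|\kappa_j|\ge b_*$, and low otherwise. Call a pair of indices good if it contains a high index and is not $1$-parallel. Every pair of a high and a low index is good. We claim that one of the following holds:
\begin{itemize}
\item[(i)] there are two disjoint good pairs;
\item[(ii)] $n\ge5$, and there are a good pair and three further high indices;
\item[(iii)] there are six high indices.
\end{itemize}

If at least two indices are low, (i) holds. Suppose exactly one is low. For $n\ge5$ we get (ii). For $n=4$, two of the three high indices form a good pair and the third is paired with the low one, which gives (i).

Suppose that all indices are high. For $n\ge6$ we have (iii). For $n=5$ they cannot be pairwise $1$-parallel, because a signed sum of five large, nearly equal numbers is large. This gives (ii). For $n=4$, order the indices lexicographically by $(\sigma_j,|\kappa_j|)$. No three of them are pairwise $1$-parallel, so $\{1,3\}$ and $\{2,4\}$ are good, and (i) holds.

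Estimate good pairs in $L^2_{t,x}$, the further high factors in (ii) and (iii) by Lemma \ref{L6}, and all remaining factors in $L^\infty$ by $\Lambda\eps$. Up to a factor $\Lambda^CY(b/L)$, the three cases give
\[
\eps^{\delta/2}(\Lambda\eps)^{n-4},\qquad\eps^{\delta/4+\delta/3}(\Lambda\eps)^{n-5},\qquad\eps^{2\delta/3}(\Lambda\eps)^{n-6}.
\]
For small $\theta$, the powers of $\eps$ absorb the dependence of $\Lambda^{Cn}$ on $n$. All the norms used are uniform with respect to translations. \qed

\begin{lemma}\label{Morawetz}
For $b\ge b_0L$ we have $Q(b)\lesssim\mathcal E$, where $\mathcal E=\Lambda^C\eps^{7\delta/12}Y(b/L)+T\Lambda^{C-s}$.
\end{lemma}

\textbf{Proof.} Take two identities $(\rho,j,R)$ and $(\rho',j',R')$ from Proposition \ref{law} with threshold $b/2$, the first as in part b). Differentiating $\iint_{x'<x}\rho(x)\rho'(x')\,dx'dx$ in time gives
\begin{align*}
\Big|\int_0^T\!\!\int(j\rho'-\rho j')\,dx\,dt\Big|\le{}&2\|\rho\|_{L^\infty_tL^1_x}\|\rho'\|_{L^\infty_tL^1_x}+\|R+R_e\|_{L^1_{t,x}}\|\rho'\|_{L^\infty_tL^1_x}\\
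&+\|\rho\|_{L^\infty_tL^1_x}\|R'+R_e'\|_{L^1_{t,x}} .
\end{align*}
We have $\|\rho\|_{L^1_x}\lesssim\Lambda^CM(b/L)$ and $\|\rho\|_{L^1_x}+\|\rho'\|_{L^1_x}\lesssim\Lambda^C\eps^2$. By Lemma \ref{multi}, the right-hand side is $\lesssim\mathcal E$.

On the left, the terms of degree at least five have symbols supported where $\max|k_j|\ge b/L$, by Proposition \ref{law} b). Since we integrate in $x$, we may multiply them by $\chi(\sum k_j/\lambda)$, and Lemma \ref{multi} applies again. We conclude that
\begin{equation}\label{interaction}
\Big|\int_0^T\!\!\int(j_2\rho_2'-\rho_2j_2')\,dx\,dt\Big|\lesssim\mathcal E .
\end{equation}
This is uniform under translations of either identity. So it remains true if $(\rho_2',j_2')$ is convolved with a translate of $\Gamma$.

Fix $\bk=(\sigma_0,\kappa)$ with $b\le\kappa\le5\Lambda$. Put $w=w_\bk$, $v_0=\sigma_0\omega'(\kappa)$ and $\rho_2=|w|^2$.

\emph{Non-parallel waves.} Let $\tilde z^\sigma=\phi_\sigma(D)z^\sigma$ with $\phi_{-\sigma_0}=1$ and $\phi_{\sigma_0}(k)=1-\chi(4(|k|-\kappa))$. By \eqref{disp}, $|\sigma\omega'(k)-v_0|\gtrsim\Lambda^{-3/2}$ within distance $1/8$ of $\supp\phi_\sigma$. Choose smooth even functions $\varsigma_\sigma$ which in this region satisfy
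\[
\varsigma_\sigma(k)=\sgn\big(\sigma\omega'(k)-v_0\big)\cdot\begin{cases}1&\text{if }\beta=0,\\ c(k)&\text{if }\beta>0.\end{cases}
\]
Let $\rho_2'=\sum_\sigma\tilde z^\sigma\varsigma_\sigma(D)\tilde z^\sigma$. For $|k|\le b/2$, \eqref{disp} shows that the weight of $\rho_2'$ is $\sigma$ if $\beta=0$ and $-\sigma_0c(k)$ if $\beta>0$. Thus Proposition \ref{law} applies.

As a form in $\tilde z$, the symbol of $j_2'-v_0\rho_2'$ on $\Pi_2$ is $(\sigma\omega'-v_0)\varsigma_\sigma>0$. Lemma \ref{positive} and the kernel bound give
\[
\Gamma*(j_2'-v_0\rho_2')\gtrsim\Lambda^{-C}\,\Gamma*|\tilde z|^2,\qquad|\Gamma*\rho_2'|\lesssim\Lambda^C\,\Gamma*|\tilde z|^2,
\]
with $C$ independent of $C_0$. The symbol of $j_2-v_0\rho_2$, as a form in $(w,\overline w)$, is $\mathcal O(\lambda)$ and smooth at scale $\lambda$. So this density is a superposition of products $w^{h_1}\overline{w^{h_2}}$ of total mass $\lesssim\lambda$. Define the finite number
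\[
\mathcal B=\sup_h\int_0^T\!\!\int|w|^2\,(\Gamma*|\tilde z|^2)^h\,dx\,dt .
\]
We insert
\[
\rho_2\,\Gamma*j_2'-j_2\,\Gamma*\rho_2'=|w|^2\,\Gamma*(j_2'-v_0\rho_2')-(j_2-v_0\rho_2)\,\Gamma*\rho_2'
\]
and its translated versions into \eqref{interaction}, and obtain $\Lambda^{-C}\mathcal B\lesssim\mathcal E+\lambda\Lambda^C\mathcal B$. For large $C_0$ the last term is absorbed.

If $\bk'=(\sigma',\kappa')$ is not $1$-parallel to $\bk$, then $w_{\bk'}=\chi((D-\kappa')/\lambda)\tilde z^{\sigma'}$. Hence $|w_{\bk'}|^2\lesssim\Gamma*|\tilde z|^2$, and the first term in $Q$ is $\lesssim\mathcal B$.

\emph{Parallel waves.} Now take $\rho_2'=\operatorname{Re}\,\overline w\,(D-\kappa)w$. Apply \eqref{interaction} once with the primed identity translated by $h$ and once with the unprimed identity translated by $h$, and add the two integrals.

The result is a quartic form in $w,\overline w,w^h,\overline{w^h}$, with wave numbers $\xi_1,-\xi_2,\xi_3,-\xi_4$ that sum to zero. Its symbol is
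\[
\sigma_0\big(\omega^{[1]}(\xi_1,-\xi_2)-\omega^{[1]}(\xi_3,-\xi_4)\big)\frac{\xi_3+\xi_4-\xi_1-\xi_2}{2}=-\sigma_0(\xi_1-\xi_4)(\xi_2-\xi_3)\,q ,
\]
where
\[
q=\int_0^1\!\!\int_0^1\omega''\big(\xi_3+t(\xi_1-\xi_2)+t'(\xi_2-\xi_3)\big)\,dt\,dt' .
\]
The factor $(\xi_1-\xi_4)(\xi_2-\xi_3)$ is the symbol of $|\partial_x(w\overline{w^h})|^2$. After a cut-off to $|\xi_j-\kappa|\le4\lambda$, the symbol $q-\omega''(\kappa)$ has a kernel of $L^1$-norm $\lesssim\lambda$. For $X=\sup_h\|\partial_x(w\overline{w^h})\|^2_{L^2_{t,x}}$, the Cauchy--Schwarz inequality therefore gives
\[
|\omega''(\kappa)|\,X\lesssim\mathcal E+\lambda X .
\]
Since $|\omega''(\kappa)|\gtrsim\Lambda^{-3/2}$, the last term is absorbed. The lemma follows after enlarging $C$ in $\mathcal E$. \qed
\medskip

We now fix $\theta$ so small that $\Lambda^C\le\eps^{-\delta/24}$ for all exponents $C$ met so far and in the next proof. Let $K_0$ be a power of two comparable to $\Lambda^{1/8}$.

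\begin{proposition}\label{low}
On $[0,T]$ we have
\[
\|\one_{|D|\le4K_0^2}\,\ell(D)\eta\|_{H^s}+\|\one_{|D|\le4K_0^2}\,v\|_{H^{s-1/2}}\lesssim\eps .
\]
\end{proposition}

\textbf{Proof.} Apply Proposition \ref{law} b) to $\rho_2=|(1-\chi(2D/b))z|^2$ and integrate \eqref{cons}. By \eqref{corr} and Lemma \ref{multi},
\[
M(b)\lesssim M_0(b/2)+\Lambda^C\eps^{\delta/2}Y(b/L)+T\Lambda^{C-s},
\]
where $M_0(b)=\|\one_{|D|\ge b}z(0)\|_{L^2}^2$. Together with Lemma \ref{Morawetz}, this gives
\begin{equation}\label{ladder}
Y(b)\lesssim M_0(b/2)+\eps^{\delta/24}\,Y(b/L)+\eps^{-9}\Lambda^{C-s}\qquad(b\ge b_0L).
\end{equation}
Choose an integer $J$, independent of $\eps$, with $\eps^{J\delta/24}\le\Lambda^{-s}$. Iterating \eqref{ladder} $J$ times and using \eqref{trivial}, we find
\begin{equation}\label{tail}
M(b)\lesssim M_0(b/L^J)+\eps^{-9}\Lambda^{C-s}\qquad(b\ge b_0L^J).
\end{equation}

Let $s'=s-1/4$ if $\beta=0$ and $s'=s+1/4$ if $\beta>0$. Frequency by frequency, the $H^{s'}$-norm of $u$ is equivalent to the $H^s\times H^{s-1/2}$-norm of $(\ell(D)\eta,v)$. By \eqref{VB},
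\[
\|\one_{|D|\le4\Lambda}v(0)\|_{H^{s-1/2}}\lesssim\eps+\Lambda^{1/2}\eps^2\lesssim\eps ,
\]
so that $\|z(0)\|_{H^{s'}}\lesssim\eps$.

Multiply \eqref{tail} by $b^{2s'}$ and sum over dyadic $b\le4K_0^2$. The terms with $M_0$ contribute $\lesssim\eps^2$. The others contribute $\lesssim\eps^{-9}\Lambda^{C-s/2}\le\eps^2$ if $s$ is large. Wave numbers below $2b_0L^J$ are controlled by the conservation of $H$. \qed

\section{The estimates for large wave numbers}
\label{sec5}

We use Bony's paraproducts $T_f$ \cite{Bo}. We write $f\equiv g$ if $\|f-g\|_{H^{2s-C}}\lesssim\|\eta\|_{H^s}+\|v\|_{H^{s-1}}$. For functions whose $H^{s-C}$-norms are bounded by this right-hand side, the standard rules are
\[
fg\equiv T_fg+T_gf,\qquad T_fT_gh\equiv T_{fg}h,\qquad F(f)-F(0)\equiv T_{F'(f)}f .
\]
Let $U=\psi-T_B\eta$ and $a=1+B_t+VB_x$. Define $\alpha>0$ by
\[
\alpha^2=a\quad\text{if }\beta=0,\qquad\alpha^2=(1+\eta_x^2)^{-3/2}\quad\text{if }\beta>0 .
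\]
We express time derivatives through \eqref{WW}. By (G), the functions $V$, $B$, $a-1$, $\alpha-1$ and $\alpha_t$ are then analytic functions of $u$, with a fixed loss of derivatives. In particular, they are small in $H^{s-C}$.

\begin{lemma}\label{para}
We have
\begin{align}
\eta_t+\partial_xT_V\eta-|D|U&\equiv0,\label{p1}\\
U_t+T_VU_x+\big(T_{\alpha^2}\ell(D)^2+T_{a-\alpha^2}-\beta T_{(\alpha^2)_x}\partial_x\big)\eta&\equiv0.\label{p2}
\end{align}
Moreover, $\cN$ is equivalent to $\|\ell(D)\eta\|_{H^s}+\|U_x\|_{H^{s-1/2}}$.
\end{lemma}

\textbf{Proof.} Let $\Psi$ be the harmonic conjugate of $\phi$ which vanishes on the bottom. Then $G(\eta)\psi=-\partial_x(\Psi|_{y=\eta})$. For $-1/4\le y\le0$, let $F(x,y)$ and $f(x,y)$ be the values of $\phi+i\Psi$ and of its complex derivative at the point $x+i(y+\eta(x))$. Thus
\[
F_x=(1+i\eta_x)f,\qquad F_y=if,\qquad if_x=(1+i\eta_x)f_y,\qquad f|_{y=0}=V-iB .
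\]
For $\Theta=F-iT_f\eta$ the paraproduct rules give, uniformly in $y$,
\[
i\Theta_x\equiv iT_{1+i\eta_x}f+T_{f_x}\eta\equiv T_{1+i\eta_x}\Theta_y .
\]
Let $\Theta^+$ be a smooth projection of $\Theta$ to the wave numbers $\xi\ge1$, and let $q=(1+i\eta_x)^{-1}$. Paraproducts preserve the sign of large wave numbers, so
\[
(\partial_y+D+T_{q-1}D)\Theta^+\equiv0 .
\]
Since $\|q-1\|_{L^\infty}$ is small, this equation is forward parabolic in $y$. The energy estimate gains half a derivative on each smaller interval ending at $y=0$. Starting from (G) and iterating, we get $\Theta^+|_{y=0}\equiv0$. As $\Theta|_{y=0}=U+i(\Psi|_{y=\eta}-T_V\eta)$ with real components, this is \eqref{p1}.

Consider $\frac12v^2-\frac12(\eta_t+\eta_xv)^2/(1+\eta_x^2)$ as a function of $v$, $\eta_t$ and $\eta_x$. Its partial derivatives are $V$, $-B$ and $-BV$. Paralinearizing the second equation in \eqref{WW} therefore gives
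\[
\psi_t-T_B\eta_t+T_V\psi_x-T_{BV}\eta_x+\eta-\beta\,\partial_xT_{(1+\eta_x^2)^{-3/2}}\eta_x\equiv0 .
\]
The first five terms are $\equiv U_t+T_VU_x+T_a\eta$, and \eqref{p2} follows.

Finally, \eqref{VB} and \eqref{p1} give
\[
U_x\equiv V+T_{\eta_x}B-T_{B_x}\eta,\qquad |D|U\equiv B-T_{\eta_x}V+T_{V_x}\eta .
\]
Since $\eta_x$ is small, these relations imply the equivalence of norms. \qed
\medskip

Fix an integer $\gamma$ with $K_0^{-\gamma}\le\eps^{12}$. It depends only on $\theta$. Let $\gamma_1=\gamma_1(\gamma)$ bound the number of derivatives of coefficients needed below.

From now on, $z$, $\lambda$ and $\Gamma$ are formed with $\Lambda_1=\eps^{-\theta_1}$ in place of $\Lambda$. We write $f=\mathcal O^*(g)$ if $|f|\lesssim\Lambda_1^{C_\gamma}g$, where $C_\gamma$ depends only on $\gamma$. We choose $\theta_1$ so small that $\Lambda_1^{C_\gamma}\le K_0^{1/8}$ for the finitely many exponents that occur. Only after that do we choose $s_0$.

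With $\eta^{hi}=(1-\chi(D/\Lambda_1))\eta$, define
\[
\varpi=\Gamma*\big(|z|^2+\mathcal T\big),\qquad\mathcal T=\beta\sum_{i\le\gamma_1+1}|\partial_x^i\eta^{hi}|^2 .
\]
By \eqref{Gamma}, $\varpi(x+h)\le2(1+h^2)\varpi(x)$. If $\beta>0$, Sobolev's inequality and \eqref{pointwise} give
\begin{equation}\label{exact}
|\partial_x^i\eta|^2=\mathcal O^*(\varpi)\qquad(i\le\gamma_1).
\end{equation}

We call a function \emph{linear} if it has the form $g=\sum_\sigma m_\sigma(D)z^\sigma$, with symbols whose derivatives are bounded by powers of $\Lambda_1$ on $|k|\le8\Lambda_1$. We call it \emph{quadratic} if its derivatives up to order $\gamma_1$ are $\mathcal O^*(\varpi)+\mathcal O(\eps^{11})$. A linear function is $\mathcal O^*(\eps)$. By \eqref{pointwise}, a product of two linear functions is quadratic. By Lemma \ref{trunc},
\begin{equation}\label{gt}
\partial_tg=-\partial_x\sum_\sigma\sigma c(D)m_\sigma(D)z^\sigma+\text{quadratic}.
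\end{equation}

Each of $V$, $a-1$, $\alpha-1$ and $\alpha_t$ is the sum of a linear and a quadratic function. To see this, replace $u$ by $z$ in the corresponding analytic map and truncate its Taylor series at degree $30$. For large $s$ the error is $\mathcal O(\eps^{12})$ in $H^{\gamma_1+1}$. Then apply Lemma \ref{symbols} and \eqref{pointwise} to the terms of degree at least two. The linear parts of $\alpha_t$ and $a-\alpha^2$ are zero or come from time derivatives. By \eqref{gt}, they have the form $\partial_xg$ with $g$ linear.

Put
\[
Z=T_\alpha\ell(D)\eta+i|D|^{1/2}U,\qquad\omega_\infty(\xi)=|\xi|^{1/2}\ell(\xi).
\]
For dyadic $K\ge K_0$, let $\cM^r$ be the class of multipliers supported in $K/2\le|\xi|\le2K$ with $|\partial^i\mu|\lesssim K^{s+r-i}$. We write $Z_\mu=\mu(D)Z$. Then $\|Z_\mu\|_{L^2}\lesssim K^r$.

\begin{lemma}\label{Zeq}
For $\mu\in\cM^r$ with $r\le0$, the function $(\partial_t+V\partial_x+i\alpha\omega_\infty(D))Z_\mu$ is, up to $\mathcal O(K^{-\gamma})$ in $L^2$, a finite sum of terms $fZ_{\mu'}$ and $f\overline{Z_{\mu'}}$. Each term is of one of two kinds:\\[1mm]
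{\bf a)} $\mu'\in\cM^r$ and $f=\partial_xg+\text{quadratic}$, with $g$ linear;\\[1mm]
{\bf b)} $\beta>0$, $\mu'\in\cM^{r+1/2}$ and $f=\mathcal O^*(\varpi)$.
\end{lemma}

\textbf{Proof.} Write $Z=\zeta+i\varphi$, and abbreviate $\ell(D)$ and $\omega_\infty(D)$ by $\ell$ and $\omega_\infty$. Lemma \ref{para} gives
\begin{align*}
\zeta_t+T_V\zeta_x-T_\alpha\omega_\infty\varphi\equiv{}&\big(T_{\alpha_t}\ell+[T_V\partial_x,T_\alpha\ell]-T_\alpha\ell\,T_{V_x}\big)\eta,\\
\varphi_t+T_V\varphi_x+T_\alpha\omega_\infty\zeta\equiv{}&[T_V\partial_x,|D|^{1/2}]U+\big(T_\alpha\omega_\infty T_\alpha\ell-|D|^{1/2}T_{\alpha^2}\ell^2\big)\eta\\
&-|D|^{1/2}\big(T_{a-\alpha^2}-\beta T_{(\alpha^2)_x}\partial_x\big)\eta .
\end{align*}
Substitute $\eta\equiv\ell^{-1}T_{1/\alpha}\zeta$ and $U=|D|^{-1/2}\varphi$, and apply $\mu(D)$. We move all multipliers to the right by the standard expansion
\begin{equation}\label{expand}
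\mu(D)f\sim\sum_{i\ge0}\frac1{i!}(D^if)\,\mu^{(i)}(D),
\end{equation}
truncated at an error $\mathcal O(K^{-\gamma})$. The coefficients are bounded in $H^{s-C}$. So on functions with spectrum near $K$, paraproducts and products differ by an error of the same size. The remainders hidden in $\equiv$ contribute $\mathcal O(K^{C-s})$.

The terms without a differentiated coefficient cancel, except those containing $a-\alpha^2$. Every remaining coefficient therefore has a factor which is a spatial derivative of $V$ or $\alpha$, or is $\alpha_t$ or $a-\alpha^2$, possibly differentiated. Such a coefficient has the form stated in a).

The multiplier has order at most $r$, unless it comes from a derivative of $\alpha$ in a term of order $r+\varrho$. Then its order is at most $r+\varrho-1$, which exceeds $r$ only for $\beta>0$. In that case the derivatives of $\alpha$ are at least quadratic in derivatives of $\eta$, and \eqref{exact} gives b). Finally, $\zeta$ and $\varphi$ are combinations of $Z$ and $\overline Z$. \qed
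\medskip

Next we construct the weight. Take the identity \eqref{cons} with $R=0$ for the momentum if $\beta=0$, and for the energy if $\beta>0$. That is, let
\[
\rho_2=\sum_\sigma\sigma(z^\sigma)^2\quad\text{if }\beta=0,\qquad\rho_2=\sum_\sigma\big(c(D)^{1/2}z^\sigma\big)^2\quad\text{if }\beta>0 .
\]
Put $\Phi=\int_{-\infty}^x\Gamma*(\rho+\mathcal T)\,dx'$. For large $s$, both $R_e$ and $\partial_t\mathcal T$ are $\mathcal O(\eps^{12})$ in $L^1_x$. Hence $\Phi_t=-\Gamma*j+\mathcal O(\eps^{12})$. By \eqref{pointwise},
\begin{equation}\label{Phi1}
\Phi=\mathcal O^*(\eps^2),\qquad\partial_x^i\Phi=\mathcal O^*(\varpi)\quad(1\le i\le\gamma_1),\qquad\Phi_t=\mathcal O^*(\varpi)+\mathcal O(\eps^{12}).
\end{equation}
We apply Lemma \ref{positive} to $j_2$ if $\beta=0$ and to $\rho_2$ if $\beta>0$. The terms of higher degree are absorbed by \eqref{pointwise}. This gives
\begin{equation}\label{Phi2}
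-\Phi_t+\mathcal O(\eps^{12})\gtrsim\Lambda_1^{-C}\varpi\quad\text{if }\beta=0,\qquad\Phi_x\gtrsim\Lambda_1^{-C}\varpi\quad\text{if }\beta>0 .
\end{equation}

Let $\Delta_K=\chi(D/K)-\chi(2D/K)$ and $Z_K=K^s\Delta_KZ$. Let $r_*=0$ if $\beta=0$ and $r_*=1/2$ if $\beta>0$. With $C$ as in \eqref{Phi2}, define
\[
\mathcal Y_K=\sup_{0\le t\le T}\|Z_K\|_{L^2}^2+\eps^{-1}\Lambda_1^{-C}K^{r_*}\int_0^T\!\!\int\varpi|Z_K|^2\,dx\,dt .
\]

\begin{lemma}\label{top}
For $K\ge K_0$,
\[
\mathcal Y_K\lesssim\|Z_K(0)\|_{L^2}^2+K_0^{-1/4}\big(\mathcal Y_{K/2}+\mathcal Y_K+\mathcal Y_{2K}\big)+TK^{-\gamma}.
\]
\end{lemma}

\textbf{Proof.} For $\mu\in\cM^{r_1}$ and $\nu\in\cM^{r_2}$, we call $\int FZ_\mu\overline{Z_\nu}\,dx$ a Hermitian term. We call $\int FZ_\mu Z_\nu\,dx$ and its conjugate symmetric terms. Their order is $r=r_1+r_2$ and their coefficient is $F$.

Let $\tilde Z=K^s(\Delta_{K/2}+\Delta_K+\Delta_{2K})Z$. The functions $Z_\mu$ are convolutions of $\tilde Z$ with rapidly decaying kernels, and $\varpi$ varies moderately. If $|F|\le F_1\varpi+F_2$ with constants $F_1$ and $F_2$, a term of order $r$ is therefore
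\[
\lesssim K^r\Big(F_1\int\varpi|\tilde Z|^2dx+F_2\|\tilde Z\|_{L^2}^2\Big).
\]
We call an expression \emph{harmless} if it is
\[
\lesssim\Lambda_1^{C_\gamma}K_0^{-1/2}\eps^{-1}K^{r_*}\int\varpi|\tilde Z|^2dx+\eps^9\|\tilde Z\|_{L^2}^2+K^{-\gamma}.
\]
Since $K_0\le K$ and $K_0\le\eps^{-1}$, the following terms are harmless:
\begin{itemize}
\item order $\le0$, coefficient $\mathcal O^*(\varpi)+\mathcal O(\eps^9)$;
\item order $\le r_*$, coefficient $\mathcal O^*(\varpi)$;
\item order $\le r_*-1/2$, coefficient $\mathcal O^*(\eps^{-1}\varpi)$;
\item order $\le-\gamma$, bounded coefficient.
\end{itemize}
The time integral of a harmless expression is bounded by the last two terms in the lemma.

By Lemma \ref{Zeq} and integration by parts, for $r_1,r_2\le0$,
\begin{align}
\frac d{dt}\int FZ_\mu\overline{Z_\nu}&=\int\big(F_t+(VF)_x\big)Z_\mu\overline{Z_\nu}+i\int\big([\omega_\infty,\alpha F]Z_\mu\big)\overline{Z_\nu}+\dots,\label{herm}\\
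\frac d{dt}\int FZ_\mu Z_\nu&=\int\big(F_t+(VF)_x\big)Z_\mu Z_\nu-i\int\big([\omega_\infty,\alpha F]Z_\mu\big)Z_\nu\notag\\
&\qquad-2i\int\alpha F(\omega_\infty Z_\mu)Z_\nu+\dots\label{symm}
\end{align}
The dots stand for $\mathcal O(K^{-\gamma})$ and for terms with coefficient $Ff$, where $f$ is as in Lemma \ref{Zeq}. By \eqref{expand}, $i[\omega_\infty,\alpha F]$ equals $(\alpha F)_x\,\omega_\infty'(D)$ plus terms with coefficient $\partial_x^i(\alpha F)$ and order $\varrho-i$, $i\ge2$.

\emph{The weighted energy.} Let $Z_K^\pm$ be the part of $Z_K$ with $\pm\xi>0$. Put $W=1+\eps^{-1}\Phi$ if $\beta=0$ and $W=1\mp\eps^{-1}\Phi$ if $\beta>0$. Then $W=1+\mathcal O^*(\eps)$. We call a term \emph{principal} if it is Hermitian with coefficient $W\partial_xg$ or symmetric with coefficient $Wg$, where $g$ is linear. We claim that for some $c_0>0$
\begin{equation}\label{energy}
\frac d{dt}\int W|Z_K^\pm|^2dx+c_0\,\eps^{-1}\Lambda_1^{-C}K^{r_*}\int\varpi|Z_K^\pm|^2dx\le\mathcal P+\text{harmless},
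\end{equation}
where $\mathcal P$ is the real part of a sum of principal terms of order $\le0$.

We use \eqref{herm} with $F=W$. The terms from Lemma \ref{Zeq} are principal or harmless. So are the terms with coefficients $WV_x$ and $W\partial_x^i\alpha$. Here we use that for $\beta>0$ the function $\alpha_x$, which occurs at order $1/2$, is $\mathcal O^*(\varpi)$. The term with $VW_x=\mathcal O^*(\varpi)$ is harmless.

If $\beta=0$, then $W_t$ gives the second term on the left of \eqref{energy}, by \eqref{Phi2}. The commutator terms with a derivative on $W$ have order $\le-1/2$ and are harmless by \eqref{Phi1}.

If $\beta>0$, then $W_t$ is harmless, and so are the commutator terms with $i\ge2$. Since $\omega_\infty'$ has the sign of $\xi$, what remains is
\[
\operatorname{Re}\int\alpha W_x\big(\omega_\infty'(D)Z_K^\pm\big)\overline{Z_K^\pm}\,dx=-\eps^{-1}\int\alpha\,\Phi_x\,\big||\omega_\infty'(D)|^{1/2}Z_K^\pm\big|^2dx+\text{harmless}.
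\]
We use \eqref{Phi2} and recover $Z_K^\pm$ from $|\omega_\infty'(D)|^{1/2}Z_K^\pm$ by a convolution of size $K^{-1/4}$. This proves \eqref{energy}.

\emph{Removal of the principal terms.} Consider a principal term of order $r\le0$, normalized so that $\nu\in\cM^0$. We show that it is the time derivative of a term of order $\le0$ with coefficient $\mathcal O^*(\eps)$, up to harmless terms and principal terms of order $\le r-1/2$. The correction is given in the following table.
\[
\begin{array}{l|l|l}
\text{principal term}&\text{case}&\text{correction}\\ \hline
\int W\partial_xg\,Z_\mu\overline{Z_\nu}&\beta=0&\int Wg_1\,Z_\mu\overline{Z_\nu}\\[1mm]
\int W\partial_xg\,Z_\mu\overline{Z_\nu}&\beta>0&\int Wg\,Z_{\mu/\omega_\infty'}\overline{Z_\nu}\\[1mm]
\int Wg\,Z_\mu Z_\nu&\beta\ge0&\frac i2\int Wg\,Z_{\mu/\omega_\infty}Z_\nu
\end{array}
\]
In the first row, for $g=\sum_\sigma m_\sigma(D)z^\sigma$, we take $g_1=-\sum_\sigma\sigma c(D)^{-1}m_\sigma(D)z^\sigma$. By \eqref{gt}, $\partial_tg_1=\partial_xg+\text{quadratic}$.

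The principal term is reproduced by $F_t$ in the first row, by the leading commutator term in the second, and by the last displayed term of \eqref{symm} in the third. The other contributions are of two types.

Those which contain a derivative of $W$, or one of the factors $V$, $\alpha-1$, $f$, also contain $g$ or $g_1$. Their coefficients are $\mathcal O^*(\varpi)+\mathcal O(\eps^9)$ and their orders are $\le0$, so they are harmless. For the terms of Lemma \ref{Zeq} b), note that the corrections have order $\le-1/2$ when $\beta>0$.

The rest come from the remaining commutator terms and, in the last two rows, from $\partial_tg$. By \eqref{gt} they are harmless, or principal of order $\le r-1/2$.

After $2\gamma$ rounds the remaining principal terms have order $\le-\gamma$ and are harmless. The sum of all corrections is $\mathcal O^*(\eps)\|\tilde Z\|_{L^2}^2$. Integrating \eqref{energy} in time and adding the estimates for the two signs proves the lemma. \qed
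\medskip

\textbf{Proof of Proposition \ref{apriori}.} The assumption $\cN\le\eps_1$ gives $\mathcal Y_K\lesssim\eps^{-8}K^{1/2}$. For $K_\infty\ge K_0^2$ let
\[
\tau_K=\min\{1,\ (K/K_0^2)^\gamma,\ K_\infty/K\}.
\]
Then $\sum_K\tau_K\mathcal Y_K$ is finite, and neighboring weights differ by a factor at most $2^\gamma$.

Multiply the inequality of Lemma \ref{top} by $\tau_K$ and sum over $K\ge K_0$. For small $\eps$, the terms with the factor $K_0^{-1/4}$ are absorbed by the left-hand side. The only exception is $\tau_{K_0}\mathcal Y_{K_0/2}$, which is $\lesssim K_0^{-\gamma}\eps^{-9}\le\eps^3$. Moreover, $\sum_KTK^{-\gamma}\lesssim\eps^4$, and $\sum_K\|Z_K(0)\|_{L^2}^2\lesssim\eps^2$ by Lemma \ref{para}. Letting $K_\infty\to\infty$, we obtain
\[
\sup_{0\le t\le T}\|\one_{|D|\ge K_0^2}Z\|_{H^s}\lesssim\eps .
\]
We combine this with Proposition \ref{low} and the definitions of $U$ and $Z$. The result is
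\[
\|\ell(D)\eta\|_{H^s}+\|U_x\|_{H^{s-1/2}}\lesssim\eps+\big(\|\alpha-1\|_{L^\infty}+K_0\|B\|_{L^\infty}\big)\|\ell(D)\eta\|_{H^s}.
\]
By \eqref{size}, the bracket is $\lesssim\Lambda^C\eps$, so the last term is absorbed. Lemma \ref{para} now gives $\cN(t)\lesssim\eps$ on $[0,T]$. This proves Proposition \ref{apriori}, and with it Theorem \ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{AFM} M.J.~Ablowitz, A.S.~Fokas, Z.H.~Musslimani, On a new non-local formulation of water waves, J. Fluid Mech. 562 (2006).
\bibitem{ABZ11} T.~Alazard, N.~Burq, C.~Zuily, On the water-wave equations with surface tension, Duke Math. J. 158 (2011).
\bibitem{ABZ14} T.~Alazard, N.~Burq, C.~Zuily, On the Cauchy problem for gravity water waves, Invent. Math. 198 (2014).
\bibitem{AD} T.~Alazard, J.-M.~Delort, Global solutions and asymptotic behavior for two dimensional gravity water waves, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
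\bibitem{AIT} T.~Alazard, M.~Ifrim, D.~Tataru, A Morawetz inequality for water waves, arXiv:1806.08443.
\bibitem{AM} T.~Alazard, G.~M\'etivier, Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves, Comm. Partial Differential Equations 34 (2009).
\bibitem{BFF} M.~Berti, R.~Feola, L.~Franzoi, Quadratic life span of periodic gravity-capillary water waves, Water Waves 3 (2021).
\bibitem{BMM} M.~Berti, A.~Maspero, F.~Murgante, Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence, Ann. PDE 10 (2024).
\bibitem{Bo} J.-M.~Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, Ann. Sci. \'Ec. Norm. Sup\'er. 14 (1981).
\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, Comm. Pure Appl. Math. 57 (2004).
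\bibitem{CS} W.~Craig, C.~Sulem, Numerical simulation of gravity waves, J. Comput. Phys. 108 (1993).
\bibitem{DIP} Y.~Deng, A.D.~Ionescu, F.~Pusateri, On the wave turbulence theory of 2D gravity waves, I: deterministic energy estimates, arXiv:2211.10826.
\bibitem{Doi} S.~Doi, On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions, J. Math. Kyoto Univ. 34 (1994).
\bibitem{Du} W.-P.~D\"ull, Validity of the nonlinear Schr\"odinger approximation for the two-dimensional water wave problem with and without surface tension in the arc length formulation, Arch. Ration. Mech. Anal. 239 (2021).
\bibitem{DH} W.-P.~D\"ull, M.~He{\ss}, Existence of long time solutions and validity of the Nonlinear Schr\"odinger approximation for a quasilinear dispersive equation, J. Differential Equations 264 (2018).
\bibitem{FM} T.~Fradin, B.~Melinand, Large-time existence for the gravity water waves equations, arXiv:2611.32994.
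\bibitem{HIT} B.~Harrop-Griffiths, M.~Ifrim, D.~Tataru, Finite depth gravity water waves in holomorphic coordinates, Ann. PDE 3 (2017).
\bibitem{HuIT} J.K.~Hunter, M.~Ifrim, D.~Tataru, Two dimensional water waves in holomorphic coordinates, Comm. Math. Phys. 346 (2016).
\bibitem{HITW} J.K.~Hunter, M.~Ifrim, D.~Tataru, T.K.~Wong, Long time solutions for a Burgers-Hilbert equation via a modified energy method, Proc. Amer. Math. Soc. 143 (2015).
\bibitem{IPT} M.~Ifrim, B.~Pineau, D.~Tataru, Rough global solutions for 3D gravity waves with nonlocalized data, arXiv:2611.36584.
\bibitem{IT17} M.~Ifrim, D.~Tataru, The lifespan of small data solutions in two dimensional capillary water waves, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{IT1} M.~Ifrim, D.~Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I, arXiv:2205.12212.
\bibitem{IT2} M.~Ifrim, D.~Tataru, Long time solutions for 1D cubic dispersive equations, Part II: the focusing case, arXiv:2210.17007.
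\bibitem{IT3} M.~Ifrim, D.~Tataru, Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schr\"odinger flow, arXiv:2306.00570.
\bibitem{IP} A.D.~Ionescu, F.~Pusateri, Global solutions for the gravity water waves system in 2d, Invent. Math. 199 (2015).
\bibitem{La} D.~Lannes, The Water Waves Problem: Mathematical Analysis and Asymptotics, Amer. Math. Soc., 2013.
\bibitem{PV} F.~Planchon, L.~Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{SSZ} G.~Schneider, D.A.~Sunny, D.~Zimmermann, The NLS approximation makes wrong predictions for the water wave problem in case of small surface tension and spatially periodic boundary conditions, J. Dynam. Differential Equations 27 (2015).
\bibitem{Wu} S.~Wu, The quartic integrability and long time existence of water waves in 2D, in: Abel Symposia, vol. 18, Springer, 2025.
\bibitem{Za} V.E.~Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, J. Appl. Mech. Tech. Phys. 9 (1968).
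\bibitem{Zh} F.~Zheng, Long-term regularity of 2D gravity water waves, arXiv:2206.10350.
\end{thebibliography}

\end{document}
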